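\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Sone{{\mathbb S}^1}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\PP{{\mathcal P}}
\def\RR{{\mathcal R}}
\def\W{{\mathcal W}}
\def\X{{\mathcal X}}
\def\nn{{\mathbf n}}
\def\id{\operatorname{id}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Divergence of dissipative Lindstedt expansions]
{Divergence of the Lindstedt expansions of KAM tori in mechanical systems with friction}
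\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A friction proportional to the velocity turns a symplectic map into a conformally symplectic one. KAM tori survive if a drift is adjusted, and they can be expanded in powers of the friction. Calleja, Celletti and de la Llave showed that these expansions are asymptotic to functions which are analytic outside a sequence of balls accumulating at zero friction. They conjectured that, for generic systems, the balls cannot be filled.

We show that for mechanical maps no genericity is needed. We consider $y'=\lambda y+\mu+\nabla V(x)$, $x'=x+y'$, in any dimension. For \emph{every} non-constant analytic potential which is small in the sense of KAM theory, and for almost every KAM frequency, the Lindstedt series diverges and infinitely many of the balls cannot be filled. For potentials of any size, divergence persists up to breakdown for all but countably many couplings. We also prove divergence, for almost every KAM frequency, in the dissipative spin--orbit problem with every eccentricity $0<e<1$ and every small oblateness.

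The proof uses the frequency as a complex parameter. Convergence for a set of frequencies of positive measure produces invariant tori which are exactly at resonance and lack one harmonic. A fixed point equation without loss of derivatives continues these tori along the resonance to infinite imaginary frequency, where the obstruction to their existence can be computed.
\end{abstract}

\maketitle

\section{Introduction}

Weak friction is commonly treated by expanding around a conservative motion. Much of the work on such expansions has been motivated by the following models:
\begin{itemize}
\item the dissipative standard map and its versions with several degrees of freedom, see \cite{BC19,BdlL23};
\item the spin--orbit problem with a tidal torque, see \cite{CC09}.
\end{itemize}
These systems multiply the symplectic form by a constant $\lambda$. A KAM torus of the conservative system, with frequency $\omega$, continues to a quasi-periodic attractor if a drift is adjusted \cite{CCdlL13}. The attractor has a formal expansion in powers of $\lambda-1$, its \emph{Lindstedt series}, and the basic question about this series is whether it converges.

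Calleja, Celletti and de la Llave \cite{CCdlL17} proved that the torus is analytic in $\lambda$ outside small balls around the resonances $\lambda=e^{ik\cdot\omega}$, which accumulate at $\lambda=1$. This is a lower bound for the domain of analyticity. They conjectured that for a generic family the balls do contain singularities \cite[Conjecture 22]{CCdlL17}, which would force the series to diverge.

A generic statement would leave each of the models above undecided. For the standard map, the obstruction at the $k$-th resonance is an infinite sum of terms with small divisors. It is exponentially small in $k$, and it has to be shown not to vanish for arbitrarily large $k$, with the map held fixed.

In this paper we prove divergence for individual systems.
\begin{itemize}
\item For every non-constant small analytic potential, in any dimension, and for almost every KAM frequency, the series diverges. We identify infinitely many balls which cannot be filled (Theorem~\ref{main}). Thus free motion is the only case in which the series converges for a set of frequencies of positive measure.
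\item Far from the integrable limit, divergence holds up to breakdown for all but countably many couplings. For trigonometric potentials this is true for every Diophantine frequency (Theorem~\ref{far}).
\item In the spin--orbit problem with small oblateness, the series diverges for almost every KAM frequency unless the orbit is circular (Theorem~\ref{spin}).
\end{itemize}

\subsection{Divergence in small divisor problems}
For the scaling in which the potential vanishes together with the friction, the series were computed by Bustamante and Calleja \cite{BC19}, and Gevrey upper bounds were proved by Bustamante and de la Llave \cite{BdlL22,BdlL23}. We know of no earlier proof of divergence for a given conformally symplectic system.

For Birkhoff normal forms and their normalizing transformations, divergence in the generic case is due to Siegel \cite{Sie54}, P\'erez-Marco \cite{PM03} and Krikorian \cite{Kri22}. Those arguments vary the system, whereas we vary only the torus. The passage from Theorem~\ref{main} to Theorem~\ref{far} does use a parameter, in the spirit of \cite{PM03}.

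Complex frequencies were introduced in KAM theory by Arnold \cite{Arn61} and Herman \cite{Her85}. The work closest to our method is that of Carminati, Marmi and Sauzin \cite{CMS14}, see also \cite{Hel26}. They continue the invariant circles of conservative standard-like maps to complex frequencies, and show that the family is determined by its values on any set of positive measure. We need such a continuation \emph{on} a resonance, where the invariance equation is overdetermined and no KAM theorem applies. Evaluating a quantity at imaginary infinity recalls Herman's method for Lyapunov exponents \cite{Her83}.

\subsection{Description of the set up and of the argument}
Let $\T^d=\R^d/2\pi\Z^d$ and let $V:\T^d\to\R$ be analytic. We study the maps
\begin{equation}\label{map}
f_{\mu,\lambda}(x,y)=(x+y',y'),\qquad y'=\lambda y+\mu+\nabla V(x),
\end{equation}
with conformal factor $\lambda\in\C$ and drift $\mu\in\C^d$. An invariant torus is described by a hull function $x=\theta+u(\theta)$. The argument has three ingredients.
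\begin{itemize}
\item[$(i)$] If the torus is analytic across $\lambda=e^{ik\cdot\omega}$ for a set of $\omega$ of positive measure, then at this value of $\lambda$ the $k$-th Fourier coefficient of $u$ vanishes.
\item[$(ii)$] Tori with this property are fixed points of a contraction which is holomorphic in $\omega$, with estimates independent of $k$. By Privalov's uniqueness theorem, the fixed point still solves the invariance equation for complex $\omega$.
\item[$(iii)$] As $\Im\omega\to\infty$ along the resonance, $|\lambda|\to\infty$ and $u\to0$. The $k$-th harmonic of the equation then has an explicit leading term, which is not zero.
\end{itemize}

Sections~\ref{sec:def} and~\ref{sec:inv} contain definitions and the results that we quote. The theorems for maps are stated in Section~\ref{sec:main}. Section~\ref{sec:lin} treats the linearized equation, and the steps $(i)$, $(ii)$, $(iii)$ are carried out in Sections~\ref{sec:obs}, \ref{sec:fix} and~\ref{sec:proof}. Theorem~\ref{far} is proved in Section~\ref{sec:far}. Appendix~\ref{sec:flows} deals with the spin--orbit problem.

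\section{Some definitions}\label{sec:def}

Vectors carry the Euclidean norm and matrices the operator norm. The product $a\cdot b$ is bilinear, and $\br j=1+|j|$. For $t,\eta\ge0$, let $\W^{t,\eta}$ be the Banach algebra of functions $g=\sum_j\hat g_je^{ij\cdot\theta}$ such that
\[
\|g\|_{t,\eta}=\sum_{j\in\Z^d}|\hat g_j|\,\br j^te^{\eta|j|}<\infty .
\]
We omit $\eta$ when it is zero. By the Cauchy--Schwarz inequality,
\begin{equation}\label{interp}
\|g\|_t^2\le\|g\|_0\,\|g\|_{2t}.
\end{equation}
We fix $0<\rho\le1$ and write $\|V\|=\|V\|_{0,\rho}$. Since $\|e^{ij\cdot u}\|_{t,\eta}\le e^{|j|\|u\|_{t,\eta}}$, the Fourier series of $V$ gives
\begin{equation}\label{comp}
\|D^nV(\id+u)\|_{t,\eta}\le C_{n,t}\|V\|\qquad\text{if }\eta\le\rho/4,\ \|u\|_{t,\eta}\le\rho/4,
\end{equation}
and the composition is holomorphic in $u$.

\subsection{Diophantine properties}
We fix $0<\nu\le1/2$ and $\tau>0$, and we write $q^j=e^{ij\cdot\omega}$. For $j\ne0$ and $n=0,1,2$ we set
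\[
r_{n,j}=\nu|j|^{-\tau}\big(c_d|j|^{-d-1}\big)^n,\qquad c_d=\Big(32\sum_{j\ne0}|j|^{-d-1}\Big)^{-1}.
\]

\begin{definition}
For $\omega\in\R^d$ let
\[
\Lambda_n(\omega)=\{\lambda\in\C:\ |\lambda-q^j|\ge r_{n,j}\text{ for all }j\ne0\},
\]
so that $\Lambda_0\subset\Lambda_1\subset\Lambda_2$. Let $\D=\{\omega:1\in\Lambda_0(\omega)\}$ be the set of Diophantine vectors with constants $\nu,\tau$.

We denote by $\B_k$ the open ball with center $q^k$ and radius $r_{1,k}$, and by $\frac12\B_k$ the concentric ball of half the radius. We say that $k\neq0$ is \emph{exposed} if $q^k\notin\B_j$ for all $j\ne0,k$. We denote by $\D_k$ the closed set of $\omega\in\D$ for which $k$ is exposed.
\end{definition}

Unless otherwise indicated, constants $C$ depend only on $d,\rho,\nu,\tau$. In particular they do not depend on $k$. We will use the exponents
\[
\ell=\tau+2d+3,\qquad \sigma=4\ell+1,\qquad s=3\sigma+2d+4 .
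\]

\subsection{Geometry of the excluded balls}

\begin{lemma}\label{circle}
Let $n\in\{0,1\}$, $\lambda_0\in\C$ and $R>0$. Assume that every $j\ne0$ satisfies $|\lambda_0-q^j|\ge r_{n,j}$ or $r_{n,j}\le8R$. Then, for some $r\in(R,2R)$, the circle $|\lambda-\lambda_0|=r$ lies in $\Lambda_{n+1}$.
\end{lemma}

\begin{proof}
If $r_{n,j}>8R$, all these circles are at distance at least $r_{n,j}/2$ from $q^j$. Any other $j$ excludes an interval of radii of length $2r_{n+1,j}\le16Rc_d|j|^{-d-1}$. The total excluded length is at most $R/2$.
\end{proof}

\begin{lemma}\label{accum}
Let $\Sigma\subset\Z^d\setminus\{0\}$ be infinite. For almost every $\omega$, every closed arc $I\subset\Sone$ with rational endpoints, length $|I|>0$ and $\dist(I,\Lambda_0(\omega))\le|I|$ contains $q^k$ for infinitely many exposed $k\in\Sigma$.
\end{lemma}

\begin{proof}
We take $\omega\in\T^d$, with the normalized measure. Given a measurable set $F$ and an arc $I'$, the measure of $\{\omega\in F:q^n\in I'\}$ is at most $|I'|/2\pi$ for $n\ne0$. By the Riemann--Lebesgue lemma it tends to $|F||I'|/2\pi$ as $|n|\to\infty$.

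Fix $I$ and $N$. Let $F$ be the set of $\omega$ such that $\dist(I,\Lambda_0(\omega))\le|I|$ and no exposed $k\in\Sigma$ with $|k|>N$ has $q^k\in I$. Let $\omega\in F$, $k\in\Sigma$, $|k|>N$ and $q^k\in I$. Then $|q^{k-j}-1|<r_{1,j}$ for some $j\ne0,k$. This $j$ satisfies $r_{0,j}<4|I|$, since otherwise $|q^k-q^j|\ge r_{0,j}-2|I|\ge r_{1,j}$. So $q^{k-j}$ lies in an arc around $1$ of length $4\pi c_d|I||j|^{-d-1}$.

We sum the measures over $j$ and let $k\to\infty$ in $\Sigma$. Dominated convergence gives $|F||I|\le\frac\pi8|F||I|$, so $|F|=0$.
\end{proof}

\section{The invariance equation}\label{sec:inv}

Let $Tu=u(\cdot+\omega)$ and $u^\pm=T^{\pm1}u$. The embedding $K=(\id+u,\ \omega+u-u^-)$ satisfies $f_{\mu,\lambda}\circ K=K(\cdot+\omega)$ if and only if
\begin{equation}\label{inv}
Lu=\nabla V(\id+u)+\mu-(1-\lambda)\omega,
\end{equation}
where
\[
L=T-(1+\lambda)+\lambda T^{-1}=(T-\lambda)(1-T^{-1}).
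\]
We fix the origin of $\theta$ by requiring $\hat u_0=0$. The average of \eqref{inv} determines $\mu$, so we refer to $u$ alone as a \emph{solution}.

\subsection{KAM tori and Lindstedt series}
We quote the a-posteriori theorem of \cite{CCdlL13}, in the form for complex $\lambda$ given in \cite[Theorem 14, Lemma 15, Corollary 18]{CCdlL17}.

\begin{proposition}\label{kam}
Let $\omega\in\D$ and $\lambda\in\Lambda_2(\omega)$ with $1/2\le|\lambda|\le2$. Let $u_a$ be analytic on a complex strip which $\id+u_a$ maps well inside the domain of $V$. Assume that $u_a$ solves \eqref{inv} with an error $E$ and satisfies the non-degeneracy condition {\bf H3} of \cite{CCdlL17}. If $E$ is small enough, there is a locally unique solution at distance $O(\|E\|)$ from $u_a$ on a smaller strip.

The constants depend only on $d,\nu,\tau$, on the domains, and on bounds for $V$, $u_a$ and the non-degeneracy constants. If the data are continuous or holomorphic in a parameter, so is the solution.
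\end{proposition}

Condition {\bf H3} asks that a certain $2d\times2d$ matrix of averages be invertible. It holds uniformly for $u_a=0$ when $V$ is small. Hence for small $\|V\|$ we obtain the \emph{KAM solution} $u_\lambda$, for all $\lambda$ as above, with
\begin{equation}\label{kamsmall}
\|u_\lambda\|_s\le C\|V\|.
\end{equation}
At each such point $\lambda_0$ there is a formal solution in powers of $\lambda-\lambda_0$ with constant term $u_{\lambda_0}$ \cite[Proposition 24]{CCdlL17}. This is the \emph{Lindstedt series} at $\lambda_0$. In the same way, if $\lambda(\eps)=1+\alpha\eps^a+O(\eps^{a+1})$ is analytic, with $\alpha\ne0$, there is a Lindstedt series in powers of $\eps$.

\subsection{Automatic reducibility}
We use automatic reducibility in its Lagrangian form, which for $\lambda=1$ is found in \cite{SZ89,LM01}. For a solution $u$ set
\[
M=I+Du,\qquad B=D^2V(\id+u),\qquad S=(M^-)^\top M .
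\]
Differentiating \eqref{inv} gives $LM=BM$. For any function $v$, let
\begin{equation}\label{pdef}
p=(M^-)^\top v-M^\top v^- .
\end{equation}
Then $(T-\lambda)p=M^\top Lv-(LM)^\top v$. Since $B$ is symmetric,
\begin{equation}\label{wronski}
(T-\lambda)p=M^\top(L-B)v .
\end{equation}
We call $u$ \emph{Lagrangian} if $S$ is symmetric. In that case
\begin{equation}\label{factor}
p=S(1-T^{-1})w\qquad\text{for }v=Mw .
\end{equation}

Taking $v=M$ in \eqref{wronski} gives $(T-\lambda)(S-S^\top)=0$. The average of $S$ is $I+\sum_jq^{-j}(\hat u_j\cdot\hat u_{-j})\,jj^\top$, which is symmetric. Hence every solution is Lagrangian if $\lambda\ne q^j$ for all $j\ne0$. By continuity, so is every member of a family of solutions which is holomorphic in $\lambda$ on an open set.

\section{Statement of the main results}\label{sec:main}

The \emph{spectrum} of $V$ is $\{j\ne0:\hat V_j\ne0\}$. If it is infinite, we denote it by $\Sigma(V)$. If it is finite, we let $\Sigma(V)$ consist of the spectrum together with all the positive integer multiples of the vertices of its convex hull. Thus $\Sigma(V)$ is infinite for every non-constant $V$. For the standard map, $\Sigma(V)=\Z\setminus\{0\}$.

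\begin{theorem}\label{main}
There is $\kappa_0=\kappa_0(d,\rho,\nu,\tau)>0$ such that, for every non-constant $V$ with $\|V\|\le\kappa_0$ and for Lebesgue almost every $\omega\in\D$, the following holds.

\smallskip
A) If $k\in\Sigma(V)$ is exposed, the ball $\B_k$ cannot be filled: no holomorphic function $\B_k\to\W^s$ agrees with the KAM solution on $\B_k\cap\Lambda_2(\omega)$. These balls accumulate at every point of $\Lambda_0(\omega)\cap\Sone$, in particular at $\lambda=1$.

\smallskip
B) The Lindstedt series at $\lambda=1$, and at every other point of $\Lambda_0(\omega)\cap\Sone$, has zero radius of convergence in $\W^s$, hence in every space of functions analytic on a strip. The same is true of the series in $\eps$, for every choice of $\lambda(\eps)$.
\end{theorem}

\begin{remark}
The sets removed in \cite{CCdlL17} are $\{|\lambda-q^k|<A^{-1}|k|^{-\tau}|\lambda-1|^{N+1}\}$. Apply Lemma~\ref{accum} to a small arc $I$ with $0<\dist(I,1)\le|I|$. All but finitely many of the balls $\B_k$ centered in $I$ lie in the corresponding removed set. So, for any $A$ and $N$, removed sets which cannot be filled accumulate at $\lambda=1$. This is the conclusion of the conjecture, for every small non-constant potential.
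\end{remark}

The next result has no smallness assumption. We say that the conservative torus of frequency $\omega$ \emph{continues up to} $\kappa_1$ if, for $\lambda=1$ and the potentials $\kappa V$, $0\le\kappa\le\kappa_1$, there is an analytic curve of solutions $u^\kappa$ in some $\W^{0,\eta}$, $\eta>0$, which starts at $u^0=0$ and satisfies {\bf H3}.

\begin{theorem}\label{far}
Let $V$ be any non-constant analytic potential. For almost every $\omega\in\R^d$, if the conservative torus continues up to $\kappa_1$, then for all but countably many $\kappa\in[0,\kappa_1]$ its Lindstedt series in $\lambda-1$ diverges in every $\W^{0,\eta}$, $\eta>0$. If $V$ is a trigonometric polynomial, this holds for every Diophantine $\omega$.
\end{theorem}

\begin{remark}
We use the mechanical form \eqref{map}, with $V$ independent of $\lambda$. The theorems do not cover arbitrary conformally symplectic families, nor the scaling of \cite{BC19}. We do not know whether the null set in Theorem~\ref{main} can be non-empty.
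\end{remark}

From now on $\delta>0$ is a sufficiently small constant, and $\kappa_0$ is chosen small after $\delta$. Both depend only on $d,\rho,\nu,\tau$. A solution is \emph{small} if $\|u\|_s\le\delta$. By \eqref{kamsmall} we may assume that $\|u_\lambda\|_s\le\delta/2$.

\section{A left inverse for the linearized equation}\label{sec:lin}

Let $\PP_k\subset\C^d$ be the set of frequencies
\[
\omega=\omega_0+z\nn,\qquad \omega_0\in\D_k,\quad \nn\in\R^d,\quad k\cdot\nn>0,\quad \Im z\le-|\Re z| .
\]
It contains $\D_k$. We treat two situations at once:
\begin{itemize}
\item[(a)] $J=\{0\}$, $\omega\in\D$ and $\lambda\in\Lambda_2(\omega)$;
\item[(b)] $J=\{0,k\}$, $\omega\in\PP_k$ and $\lambda=q^k$, so that $|\lambda|\ge1$.
\end{itemize}
Let $\Pi_J$ be the projection on the harmonics in $J$, let $\Pi=1-\Pi_J$, and let $\br j_J=1+\dist(j,J)$. We claim that the Fourier multipliers
\[
R=(1-T^{-1})^{-1}\Pi,\qquad R_\lambda=(T-\lambda)^{-1}\Pi
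\]
have symbols bounded by $C\br j_J^{\ell-1}$, and that in case (b) so does $\lambda R_\lambda$.

In case (a) this is the definition of $\D$ and $\Lambda_2$. In case (b), for $j\notin J$, the definition of $\D_k$ gives
\[
|e^{ij\cdot\omega_0}-1|\ge\max(r_{1,j},r_{1,k-j})\ge C^{-1}\br j_J^{1-\ell}.
\]
If $x$ is real and $|\Re z'|\le|\Im z'|$, then $\dist(x+z',2\pi\Z)\ge\dist(x,2\pi\Z)/\sqrt2$. Moreover $|e^{iw}-1|\ge C^{-1}\min(1,\dist(w,2\pi\Z))$ for all $w\in\C$. Hence $|q^{\pm j}-1|\ge C^{-1}\br j_J^{1-\ell}$ on $\PP_k$. The claim follows, because $q^j-\lambda=\lambda(q^{j-k}-1)$ and $\br{k-j}_J=\br j_J$.

Given any four matrix functions $M,M^+,M^-,B$, put $S=(M^-)^\top M$ and define
\begin{align}
G_0&=MRS^{-1}R_\lambda M^\top,\notag\\
Hv&=\Pi_J\big[(M^--I)^\top v\big]-T^{-1}\Pi_J\big[(M^+-I)^\top v\big],\label{Hdef}\\
\K v&=M\,\Pi_J\big[(M^{-1}-I)v\big]+MRS^{-1}Hv-G_0\Pi_J[Bv],\notag\\
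G&=(1-\K)^{-1}G_0 .\notag
\end{align}

\begin{lemma}\label{left}
There is a constant $\delta_1>0$ with the following properties, in both cases {\rm(a)} and {\rm(b)}. If $M-I$, $M^\pm-I$ and $B$ have norm at most $\delta_1$ in $\W^{2\ell,\eta}$, then $G:\W^{2\ell,\eta}\to\W^{0,\eta}$ has norm at most $C$ and is holomorphic in these four matrices.

If moreover $\omega$ is real and the matrices are those of a Lagrangian solution, then
\begin{equation}\label{leftinv}
G\,\Pi(L-B)v=v\qquad\text{whenever }v,Lv\in\W^{2\ell}\text{ and }\Pi_Jv=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\X^t$ be defined as $\W^{t,\eta}$, with $\br j_J$ in place of $\br j$. Then $\W^{t,\eta}\subset\X^t$ and $\X^0=\W^{0,\eta}$. Since $\br{j+l}_J\le\br j_J\br l$, multiplication by $g$ has norm at most $\|g\|_{t,\eta}$ on $\X^t$. The operators $R,R_\lambda:\X^{t+\ell}\to\X^t$ have norm at most $C$. The operators $\Pi_J$ and $T^{-1}\Pi_J$ have norm at most $1$ from $\X^0$ to any $\X^t$. Therefore $G_0:\X^{2\ell}\to\X^0$ has norm at most $C$, and $\K:\X^0\to\X^0$ has norm at most $C\delta_1\le1/2$. This proves the first assertion.

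For the second, let $\phi=\Pi(L-B)v$ and $w=M^{-1}v$, and let $p$ be given by \eqref{pdef}. As $\Pi_Jv=0$, we have
\[
(L-B)v=\phi-\Pi_J[Bv],\qquad \Pi_Jp=Hv,\qquad \Pi_Jw=\Pi_J\big[(M^{-1}-I)v\big].
\]
By \eqref{wronski} and \eqref{factor},
\[
\Pi p=R_\lambda M^\top\big(\phi-\Pi_J[Bv]\big),\qquad \Pi w=RS^{-1}p .
\]
Substituting in $v=M\Pi_Jw+M\Pi w$ gives $v=G_0\phi+\K v$.
\end{proof}

\section{A consequence of analyticity across a resonance}\label{sec:obs}

Let $\E_k$ be the set of $\omega\in\D_k$ for which there is a holomorphic family $\frac12\B_k\to\W^s$ of small solutions. We choose one such family for each $\omega\in\E_k$. Our goal is to show that $\E_k$ is a null set when $k\in\Sigma(V)$.

\begin{proposition}\label{vanish}
Let $\omega\in\E_k$ be a Lebesgue density point of the closure of $\E_k$. Then the member $u$ of the family at $\lambda=q^k$ is Lagrangian and satisfies $\hat u_k=0$.
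\end{proposition}

\begin{proof}
We saw in Section~\ref{sec:inv} that the whole family is Lagrangian. Lemma~\ref{circle}, with $R=r_{1,k}/8$, gives a circle $\Gamma\subset\Lambda_2(\omega)$ around $q^k$ of radius less than $r_{1,k}/4$. Let $\omega'=\omega+\xi\in\E_k$, with $\xi$ so small that the family $u'$ of frequency $\omega'$ is defined on and inside $\Gamma$. We denote by $L'$ and $\mu'$ its operator and its drift. For each $\lambda$, the difference $v=u'-u$ satisfies
\begin{equation}\label{diff}
(L-B)v+(L'-L)u'+(1-\lambda)\xi=\mu'-\mu+Q,
\end{equation}
where $\|Q\|_t\le C\|V\|\|v\|_t^2$ for $t=0,2\ell$, by \eqref{comp}.

On $\Gamma$ we apply Lemma~\ref{left} in case (a), and then \eqref{interp}:
\[
\|v\|_0\le C\delta|\xi|+C\|V\|\|v\|_{2\ell}^2\le C\delta|\xi|+C\delta\|V\|\|v\|_0 .
\]
So $\|v\|_0\le|\xi|$ on $\Gamma$. By the maximum principle, the same bound holds at $\lambda=q^k$.

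We now set $\lambda=q^k$ and let $\xi\to0$. By \eqref{interp}, $\|v\|_2\to0$. Hence $Q$ and $(L'-L)v$ are $o(|\xi|)$ in $\W^0$, and \eqref{diff} becomes
\[
(L-B)v+(M^+-\lambda M^-)\xi=\mu'-\mu+o(|\xi|).
\]
We multiply by $M^\top$ and use \eqref{wronski}, together with $M^\top M^+=TS$ and $M^\top M^-=S$. This gives
\begin{equation}\label{key}
(T-\lambda)(p+S\xi)=M^\top(\mu'-\mu)+o(|\xi|).
\end{equation}
Let $\xi^*$ be the average of $p+S\xi$. Since $\|v\|_0\le|\xi|$ and $\hat v_0=0$, we have $|\xi^*-\xi|\le C\delta|\xi|$. The harmonics $0$ and $k$ of \eqref{key} read
\[
(1-\lambda)\xi^*=\mu'-\mu+o(|\xi|),\qquad 0=ik\,\big(\hat u_k\cdot(\mu'-\mu)\big)+o(|\xi|).
\]
As $\lambda\ne1$, we conclude that $|\hat u_k\cdot\xi|\le C\delta|\hat u_k||\xi|+o(|\xi|)$.

At a density point we can let $\xi/|\xi|$ tend to any coordinate vector. Therefore $|\hat u_k|\le C\delta\sqrt d\,|\hat u_k|$, and $\hat u_k=0$.
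\end{proof}

\section{Continuation of resonant tori to complex frequencies}\label{sec:fix}

\subsection{From a Newton map to a contraction}
A Newton map $\Psi$ loses derivatives, but at a solution it satisfies both $\Psi(g)=g$ and $D\Psi(g)=0$. The second identity allows us to subtract the part of $\Psi$ which causes the loss. The idea of replacing a Nash--Moser iteration by paralinearization is due to H\"ormander \cite{Hor90}, and was brought to KAM theory by Alazard and Shao \cite{AS23}. The following elementary form of it suffices here.

\begin{lemma}\label{contraction}
Let $\Psi$ be holomorphic from $\{\|g\|_\sigma<8\delta\}\subset\W^\sigma$ to $\W^0$. Assume that
\begin{equation}\label{psibound}
\|\Psi(g)\|_{0,\eta}\le\Theta\qquad\text{whenever }0\le\eta\le\rho/4,\ \|g\|_{\sigma,\eta}<8\delta .
\end{equation}
Let $P_j$ be the projection on the harmonics $|l|\le\br j^{3/4}$, and define $\Phi$ by
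\[
\widehat{\Phi(g)}_j=\big[\Psi(g)-D\Psi(g)(g-P_jg)\big]^\wedge_j .
\]
If $\Theta/\delta$ is small enough, $\Phi$ is a $\frac12$-contraction of the ball $\|g\|_s\le\delta$. Its fixed point is bounded in every $\W^t$ by a constant $C_t$ independent of $\Psi$. Any $g$ in this ball with $\Psi(g)=g$ and $D\Psi(g)=0$ is the fixed point.
\end{lemma}

\begin{proof}
Let $\|g\|_s<2\delta$. For $\eta=\frac\rho4\br j^{-3/4}$ we have $\|P_jg\|_{\sigma,\eta}<8\delta$. So \eqref{psibound} gives
\[
\big|\widehat{\Psi(P_jg)}_j\big|\le\Theta\exp\big(-\tfrac\rho4|j|\br j^{-3/4}\big).
\]
By the Cauchy estimates for the Taylor series of $\Psi$ at $g$, for $t\ge s$,
\begin{align*}
\|\Psi(g)-D\Psi(g)(g-P_jg)-\Psi(P_jg)\|_0&\le\Theta\delta^{-2}\|g-P_jg\|_\sigma^2\\
&\le\Theta\delta^{-2}\|g\|_t^2\,\br j^{-\frac32(t-\sigma)}.
\end{align*}
By the choice of $s$, we have $\frac32(t-\sigma)\ge t+d+2$. Summing over $j$, we obtain
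\begin{equation}\label{gain}
\|\Phi(g)\|_{t+1}\le C_t\Theta\big(1+\delta^{-2}\|g\|_t^2\big),\qquad t\ge s .
\end{equation}
In particular $\Phi$ is holomorphic from $\{\|g\|_s<2\delta\}$ to $\W^s$, with bound $C\Theta$. On the ball of radius $\delta$ its derivative is bounded by $C\Theta/\delta$. This gives the contraction. The bounds on the fixed point follow from \eqref{gain} by induction, and the last assertion follows from the definition of $\Phi$.
\end{proof}

\subsection{The Newton map on a resonance}
We now work in case (b), so that $\lambda=q^k$ is a function of $\omega$.

\begin{proposition}\label{extend}
There is a continuous map $\PP_k\ni\omega\mapsto u(\omega)\in\W^0$, holomorphic on every open subset of a complex line contained in $\PP_k$, such that:
\begin{itemize}
\item[$(i)$] $\|u(\omega)\|_0\le\rho/4$, and $\|u(\omega)\|_t\le C_t|\lambda|^{-1}$ for every $t$;
\item[$(ii)$] if $\omega\in\D_k$ and $u$ is a small Lagrangian solution at $\lambda=q^k$ with $\hat u_k=0$, then $u=u(\omega)$.
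\end{itemize}
\end{proposition}

\begin{proof}
For complex $\omega$ the shift $T$ is unbounded, so we take $g=Lu$ as the unknown. Given $g\in\W^{\sigma,\eta}$, define
\begin{equation}\label{shifts}
u=RR_\lambda g,\qquad u^-=(R-\Pi)R_\lambda g,\qquad u^+=R(\Pi+\lambda R_\lambda)g .
\end{equation}
The last two multipliers are $T^{-1}RR_\lambda$ and $TRR_\lambda$. All three functions have norm at most $C\|g\|_{\sigma,\eta}$ in $\W^{2\ell+1,\eta}$. Put
\[
M=I+Du,\quad M^\pm=I+Du^\pm,\quad B=D^2V(\id+u),\quad N(g)=\Pi\nabla V(\id+u).
\]
Let $G$ be the operator of Lemma~\ref{left} for these matrices, and define
\[
\Psi_\omega(g)=N(g)-\Pi B\,G\,\Pi\big(g-N(g)\big).
\]
By \eqref{comp} and Lemma~\ref{left}, $\Psi_\omega$ satisfies the hypotheses of Lemma~\ref{contraction} with $\Theta=C\|V\|$. Let $g(\omega)$ be the fixed point and let $u(\omega)=RR_\lambda g(\omega)$. Then $(i)$ follows from the bound on $\lambda R_\lambda$.

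The symbols of $R$, $R_\lambda$, $\lambda R_\lambda$ are $O(\br j^{\ell-1})$. As operators $\W^{t+\ell}\to\W^t$, they are therefore limits in norm of their truncations, uniformly on $\PP_k$. Hence they are continuous in $\omega$, and holomorphic along complex lines. The same is then true of $\Psi_\omega$, of $D\Psi_\omega$ by Cauchy's formula, of $\Phi_\omega$, and of its fixed point.

Let $u$ be as in $(ii)$ and let $g=Lu$. Since $\Pi_Ju=0$, we have $u=RR_\lambda g$ and $g=N(g)$. So $\|g\|_s\le C\|V\|\le\delta$ and $\Psi_\omega(g)=g$. Let $\dot g\in\W^\sigma$ and $v=RR_\lambda\dot g$. Then $Lv=\Pi\dot g$, and by \eqref{leftinv}
\[
D\Psi_\omega(g)\dot g=\Pi Bv-\Pi B\,G\,\Pi(L-B)v=0 .
\]
Lemma~\ref{contraction} gives $g=g(\omega)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Extreme harmonics of trigonometric potentials}
The next lemma is the positivity argument familiar from the semi-standard map \cite{GP81}. Let $V$ be a trigonometric polynomial and let $b$ be a vertex of the convex hull of its spectrum. Choose $\nn\in\R^d$ such that
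\begin{equation}\label{vertex}
b\cdot\nn>j\cdot\nn\quad\text{for all }j\ne b\text{ in the spectrum.}
\end{equation}
Taking $j=-b$ shows that $b\cdot\nn>0$.

\begin{lemma}\label{top}
Let $\RR$ be a scalar Fourier multiplier with symbol $\RR_j$. Let $u=\sum_{n\ge1}z^nu_n$ be the formal solution of $u=z\RR\nabla V(\id+u)$, and write $\nabla V(\id+u)=\sum_{n\ge1}z^{n-1}F_n$.

The harmonic $mb$ is absent from $F_1,\dots,F_{m-1}$. Its coefficient in $F_m$ is a polynomial in $\RR_b,\dots,\RR_{(m-1)b}$, which does not vanish if these numbers are non-zero and have the same argument.
\end{lemma}

\begin{proof}
By induction, the harmonics of $F_n$ and $u_n$ are sums of $n$ elements of the spectrum. By \eqref{vertex}, for $n\le m$ such a sum equals $mb$ only if $n=m$ and all its terms are $b$.

Let $\psi_n$ be the coefficient of the harmonic $nb$ in $ib\cdot u_n$, and let $\psi=\sum\psi_nz^n$. Write $[z^n]$ for the coefficient of $z^n$. The coefficient of the harmonic $nb$ in $F_n$ is $ib\,\hat V_b\,[z^{n-1}]e^\psi$, and so
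\[
\psi_n=-|b|^2\,\hat V_b\,\RR_{nb}\,[z^{n-1}]e^\psi .
\]
If the numbers $-\hat V_b\RR_{nb}$, $n<m$, are positive multiples of $\alpha\neq0$, then by induction $\psi_n$ and $[z^n]e^\psi$ are positive multiples of $\alpha^n$ for $n<m$.
\end{proof}

\subsection{The limit of infinite imaginary frequency}
We use the uniqueness theorem of F. and M. Riesz and Privalov \cite[Chapter 6]{Pom92}. It states that a function holomorphic in a Jordan domain with rectifiable boundary, continuous on the closure, and zero on a boundary set of positive length, is identically zero.

\begin{proposition}\label{null}
If $\|V\|\le\kappa_0$ and $k\in\Sigma(V)$, then $\E_k$ is a null set.
\end{proposition}

\begin{proof}
Let $Z$ be the closed set of $\omega\in\D_k$ for which the function $u=u(\omega)$ of Proposition~\ref{extend} satisfies
\begin{equation}\label{over}
u=RR_\lambda\nabla V(\id+u),\qquad \big[\nabla V(\id+u)\big]^\wedge_k=0 .
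\end{equation}
Every solution at $\lambda=q^k$ with $\hat u_k=0$ satisfies \eqref{over}. By Propositions~\ref{vanish} and~\ref{extend} and the Lebesgue density theorem, $\E_k\setminus Z$ is a null set. Suppose that $Z$ has positive measure.

If $\hat V_k\ne0$, let $\nn=k$. Otherwise $k=mb$ for a vertex $b$, and we take $\nn$ as in \eqref{vertex}. By Fubini's theorem there are $\omega_0\in\R^d$ and a compact set $Z'\subset\R$ of positive length with $\omega_0+Z'\nn\subset Z$. Consider the region below a Lipschitz graph
\[
\Omega=\{\zeta\in\C:\ \Im\zeta<-\dist(\Re\zeta,Z')\}.
\]
For $\zeta\in\overline\Omega$, the frequency $\omega=\omega_0+\zeta\nn$ belongs to $\PP_k$. The Fourier coefficients of the expressions in \eqref{over} are continuous on $\overline\Omega$ and holomorphic in $\Omega$, and \eqref{over} holds on $Z'\subset\partial\Omega$. We apply the uniqueness theorem to bounded Jordan pieces of $\Omega$, and find that \eqref{over} holds throughout $\Omega$.

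Now take $\zeta=\zeta_0-iY$, with $\zeta_0\in Z'$ and $Y\to+\infty$. Then $|\lambda|=e^{Yk\cdot\nn}\to\infty$, and $u=O(|\lambda|^{-1})$ in every $\W^t$. The second equation in \eqref{over} gives $ik\hat V_k=0$ in the limit. This is a contradiction if $\hat V_k\ne0$.

Suppose that $k=mb$. The first equation in \eqref{over} reads $u=\lambda^{-1}\RR\nabla V(\id+u)$, where $\RR=\lambda RR_\lambda$ is bounded from $\W^{t+2\ell}$ to $\W^t$ uniformly in $Y$. Substituting this equation in itself $m-1$ times gives, in every $\W^t$,
\[
\nabla V(\id+u)=\sum_{n=1}^m\lambda^{1-n}F_n+O(|\lambda|^{-m}),
\]
with $F_n$ as in Lemma~\ref{top}. By the second equation in \eqref{over}, the coefficient of the harmonic $mb$ in $F_m$ tends to zero. However, $|q^b|\to\infty$, so that
\[
\RR_{nb}=\frac1{(1-q^{-nb})(q^{(n-m)b}-1)}\longrightarrow-1,\qquad0<n<m .
\]
By Lemma~\ref{top}, the limit of that coefficient is not zero. This contradiction shows that $Z$ is a null set.
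\end{proof}

For the rest of this section, let $\omega\in\D$ lie outside the sets $\E_k$, $k\in\Sigma(V)$, and outside the null set of Lemma~\ref{accum} for $\Sigma=\Sigma(V)$.

\subsection{Proof of A)}
Let $k\in\Sigma(V)$ be exposed, and suppose that a holomorphic function on $\B_k$ agrees with the KAM solution on $\B_k\cap\Lambda_2$. Lemma~\ref{circle}, with $R=r_{1,k}/2$, gives a circle in $\B_k\cap\Lambda_2$ which surrounds $\frac12\B_k$. On this circle the function is a small solution. By the maximum principle, applied first to the function and then to the error in \eqref{inv}, it is a small solution inside the circle as well. So $\omega\in\E_k$, a contradiction. The accumulation of the balls follows from Lemma~\ref{accum}.\qed

\subsection{Proof of B)}
Every neighborhood of a point $\lambda_0\in\Lambda_0\cap\Sone$ contains a ball $\B_k$ with $k\in\Sigma(V)$ exposed. Hence
\begin{equation}\label{nofamily}
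\text{no holomorphic family of small solutions exists near }\lambda_0 .
\end{equation}
If the Lindstedt series at $\lambda_0$ converged in $\W^s$, its sum would be such a family, because $\|u_{\lambda_0}\|_s\le\delta/2$.

For the series in $\eps$, write $\lambda(\eps)=1+z^a$, where $z=z(\eps)$ is a holomorphic change of variable. By Lemma~\ref{left} at $\lambda=1$, a formal solution is determined by its constant term. So the series in $z$ is the series at $\lambda=1$ with $z^a$ substituted for $\lambda-1$, and it diverges.\qed

\section{Proof of Theorem~\ref{far}}\label{sec:far}

We discard the null sets of Theorem~\ref{main} for all $\nu\in\{1/2,1/3,\dots\}$, all integer $\tau$, and all the potentials $V/n$ with $n$ a large enough integer. Let $\omega$ be a remaining Diophantine vector, or any Diophantine vector if $V$ is a trigonometric polynomial. Fix such $\nu,\tau$ with $\omega\in\D$.

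After decreasing $\eta$, the curve $u^\kappa$ extends holomorphically to a connected complex neighborhood $\mathcal U$ of $[0,\kappa_1]$, on which {\bf H3} holds uniformly. By Lemma~\ref{circle} there are arbitrarily small $r$ such that $\Gamma=\{|\lambda-1|=r\}\subset\Lambda_1$. For $\lambda\in\Gamma$, the function $u^\kappa$ solves \eqref{inv} with error $O(r)$.

Condition {\bf H3} holds there uniformly. Indeed, the lower left block of its matrix is $(\lambda-1)I$, the upper right block is bounded, and the diagonal blocks are close to their invertible values at $\lambda=1$. Proposition~\ref{kam} gives solutions $u^\kappa_\lambda=u^\kappa+O(r)$, continuous on $\mathcal U\times\Gamma$ and holomorphic in $\kappa$.

Suppose that the series converges for uncountably many $\kappa$. Then for infinitely many of them it converges in the same space, on the same disk and with the same bound. If $r$ is small, local uniqueness shows that for these $\kappa$ the sum equals $u^\kappa_\lambda$ on $\Gamma$. Therefore
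\[
\oint_\Gamma(\lambda-1)^nu^\kappa_\lambda\,d\lambda=0,\qquad n\ge0,
\]
for infinitely many $\kappa\in[0,\kappa_1]$, hence for all $\kappa\in\mathcal U$. So, for every $\kappa\in\mathcal U$, the function $u^\kappa_\lambda$ extends to a holomorphic family of solutions on $|\lambda-1|<r$, which stays within $O(r)$ of $u^\kappa$. For small $r$ and $\kappa=1/n$ with $n$ large, this contradicts \eqref{nofamily}. The first assertion is proved.

Let now $V$ be a trigonometric polynomial and let $b$ be a vertex. The Taylor coefficients of $u^\kappa_\lambda$ at $\kappa=0$ are the $u_n$ of Lemma~\ref{top} for $\RR=RR_\lambda$, $J=\{0\}$. They are rational in $\lambda$, and by the preceding paragraph they have no poles inside $\Gamma$.

Let $m$ be the first positive integer with $|q^{mb}-1|<r$, and write $q^{mb}=e^{i\beta}$ with $\beta$ small. At $\lambda=q^{mb}$,
\[
\RR_{nb}^{-1}=2e^{i\beta/2}\big(\cos(nb\cdot\omega-\beta/2)-\cos(\beta/2)\big).
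\]
For $0<n<m$ the last factor is negative, because $\dist(nb\cdot\omega,2\pi\Z)>|\beta|$. For $n=m$ it is zero. By Lemma~\ref{top}, $u_m=\RR F_m$ has a pole at $\lambda=q^{mb}$, a contradiction.\qed

\appendix
\section{The case of flows: the spin--orbit problem}\label{sec:flows}

Let $\varrho(t)$ and $f(t)$ be the radius and the true anomaly of a Keplerian orbit with eccentricity $e$, semimajor axis $1$ and period $2\pi$. The dissipative spin--orbit equation \cite{CC09}, with oblateness $\kappa$ and friction $\gamma$, is
\[
\ddot x+\gamma\dot x+\kappa\varrho(t)^{-3}\sin\big(2x-2f(t)\big)=\mu .
\]
We look for $x=\theta_1+u(\theta)$, with $\theta=(\theta_0+\omega t,t)\in\T^2$. Let $\partial=\omega\partial_1+\partial_2$. The invariance equation is
\begin{equation}\label{invf}
Lu=(\partial+\gamma)\partial u=V_x(\theta_1+u,\theta_2)+\mu-\gamma\omega,
\end{equation}
where $V=Ue^{2ix}+\bar Ue^{-2ix}$ and $U=\frac\kappa4\varrho^{-3}e^{-2if}$. The resonances are $\gamma_j=-i(j_1\omega+j_2)$, and we now set
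\[
\D=\{\omega\in\R:\ |\omega|\le1/\nu,\ \ |\gamma_j|\ge\nu|j|^{-\tau}\text{ for all }j\in\Z^2\setminus\{0\}\}.
\]
For small $\kappa$ and $\omega\in\D$, equation \eqref{invf} with $\gamma=0$ has an analytic solution $u=O(\kappa)$, and this solution has a Lindstedt series in $\gamma$ \cite{CC09,CCdlL17}.

\begin{theorem}\label{spin}
Let $0<e<1$. There is $\kappa_0=\kappa_0(e,\nu,\tau)>0$ such that, for every $0<|\kappa|\le\kappa_0$ and almost every $\omega\in\D$, the Lindstedt series in $\gamma$ has zero radius of convergence in $\W^s$.
\end{theorem}

For $e=0$ the equation is a damped pendulum in the variable $x-t$. There are then no small divisors, and the series converges.

\subsection{The changes in Sections~\ref{sec:def}--\ref{sec:fix}}
Constants may now depend on $e$. We take $d=2$ and define $\Lambda_n$, $\B_k$, $\D_k$ and $\E_k$ with $\gamma_j$ in place of $q^j$. We add the condition $|\gamma_k|\le1$ to the definition of $\D_k$, and we consider only $k=(2m,-l)$ with $m\ge2$. Lemmas~\ref{circle} and~\ref{contraction} are unchanged.

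We set $M=1+\partial_1u$, $B=V_{xx}(\theta_1+u,\theta_2)$, $S=M^2$ and $p=M\partial v-v\partial M$. There is no Lagrangian condition. The identities \eqref{wronski} and \eqref{factor} become
\[
(\partial+\gamma)p=M(L-B)v,\qquad p=S\,\partial(v/M).
\]
The multipliers are $R=\partial^{-1}\Pi$ and $R_\gamma=(\partial+\gamma)^{-1}\Pi$. In case (b), $\gamma=\gamma_k$ and $\omega=\omega_0+z$, with $\omega_0\in\D_k$ and $\Im z\le-|\Re z|$. The symbols are then $-1/\gamma_j$ and $1/\gamma_{k-j}$. They are bounded by $C\br j_J^{\ell-1}$, since $|\gamma_j(\omega)|\ge|\gamma_j(\omega_0)|/\sqrt2$. Three formulas have to be replaced.

\begin{itemize}
\item In Lemma~\ref{left}, we replace \eqref{Hdef} by
\[
Hv=\partial\,\Pi_J[(M-1)v]-2\,\Pi_J[v\,\partial M],
\]
which again equals $\Pi_Jp$ when $\Pi_Jv=0$. The operator $\partial\Pi_J$ has norm at most $|\gamma|$. So the lemma holds with $\partial M$ and $\gamma(M-1)$ in place of $M^\pm-I$.
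\item In Proposition~\ref{vanish}, equation \eqref{key} becomes
\[
(\partial+\gamma)(p+S\xi)=M(\mu'-\mu)+o(|\xi|).
\]
Here $L'-L$ loses two derivatives, which the proof allows. As $\gamma_k\ne0$ and $\hat M_k=2im\,\hat u_k$, the harmonics $0$ and $k$ give $\hat u_k=0$.
\item In Proposition~\ref{extend}, we replace \eqref{shifts} by
\[
u=RR_\gamma g,\qquad\partial u=R_\gamma g,\qquad\gamma u=(R-R_\gamma)g .
\]
These give the bounds needed in Lemma~\ref{left}. The proposition follows as before, with $(i)$ reduced to $\|u(\omega)\|_0\le\rho/4$.
\end{itemize}

Suppose that $\E_k$ is not a null set. The first part of the proof of Proposition~\ref{null} then gives, for $\omega=\zeta_0-iY$ and all $Y>0$, a function $u$, bounded in $\W^0$, such that
\begin{equation}\label{overf}
u=RR_\gamma F,\qquad\hat F_k=0,\qquad F=2i\big(Ue^{2i\theta_1}e^{2iu}-\bar Ue^{-2i\theta_1}e^{-2iu}\big).
\end{equation}

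\subsection{The obstruction is a Hansen coefficient}
Let
\[
X(m,l)=\int_0^{2\pi}\big(\varrho^{-3}e^{2if}\big)^me^{-ilt}\,dt .
\]

\begin{lemma}\label{nullf}
If $X(m,l)\ne0$, then $\E_k$ is a null set.
\end{lemma}

\begin{proof}
Otherwise \eqref{overf} holds, and we let $Y\to\infty$. For $j\notin J$ the symbol of $RR_\gamma$ is
\[
\frac1{(j_1\omega+j_2)\big((2m-j_1)\omega-l-j_2\big)} .
\]
It is bounded by $Y^{-1}$ if $j_1\in\{0,2m\}$, and by $Y^{-2}$ otherwise. Consider the Banach algebra norms
\[
|u|_n=\sum_j|\hat u_j|\,Y^{\min(j_1^+,n)},\qquad j_1^+=\max(j_1,0).
\]
We have $|u|_0=O(Y^{-1})$. If $|u|_n=O(1)$, then $\sum_j|\hat F_j|\,Y^{\min((j_1-2)^+,n)}=O(1)$. When $n\le2m-2$, the bounds on the symbol then give $|u|_{n+1}=O(1)$. So $|u|_{2m-1}=O(1)$.

Write $u=\sum u_n(\theta_2)e^{in\theta_1}$, and similarly for $F$. The polynomial $\psi=2i\sum_{n=1}^{2m-2}\omega^nu_nz^n$ has coefficients bounded in $\W^0$. The part of $u$ with $n\le0$ is $O(Y^{-1})$ in the norm $|\cdot|_{2m-1}$. The term with $\bar U$ contributes $O(Y^{-\min(n+2,\,2m-1)})$ to $F_n$ for $n\geq1$. It follows that
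\[
\omega^{n-2}F_n=2iU\,[z^{n-2}]e^\psi+O(Y^{-1}),\qquad1\le n\le2m .
\]
On the harmonics with $j_1=n$, $0<n<2m$, the operators $\omega^2RR_\gamma$ are bounded and converge strongly to $1/(n(2m-n))$. By induction on $n$, the coefficients of $\psi$ converge, and their limits satisfy
\[
\psi_n=\frac{-4U}{n(2m-n)}\,[z^{n-2}]e^\psi,\qquad1\le n\le2m-2 .
\]
In the limit the odd coefficients vanish, and $\psi_{2n}$ is a positive multiple of $(-U)^n$. Hence $\omega^{2m-2}F_{2m}$ tends to a non-zero multiple of $U^m$. The condition $\hat F_k=0$ now gives $\overline{X(m,l)}=0$.
\end{proof}

\begin{lemma}\label{hansen}
Let $0<e<1$. For all real $\alpha$ outside a finite set, the following holds. If $m$ is large enough and $l/m$ is close enough to $\alpha$, the four numbers $X(m+n,l)$, $0\le n\le3$, are not all zero.
\end{lemma}

\begin{proof}
Let $w=\exp(iE)$, where $E$ is the eccentric anomaly, and write $e=2\beta/(1+\beta^2)$ with $0<\beta<1$. The formulas of Keplerian motion give
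\[
\varrho=\frac{(w-\beta)(1-\beta w)}{(1+\beta^2)w},\qquad e^{if}=\frac{w-\beta}{1-\beta w},\qquad dt=\frac{\varrho\,dw}{iw},
\]
and $e^{-ilt}$ is holomorphic and non-zero for $w\ne0$. So $\varrho^{-3}e^{2if}$ is a constant multiple of $W=w^3/\Delta$, where $\Delta=(w-\beta)(1-\beta w)^5$. For a polynomial $P$ put
\[
\mathcal I(P)=\oint_{|w|=1}P\,\chi\,dw,\qquad\chi=W^me^{-ilt}\varrho\,w^{-1}\Delta^{-3}.
\]
Then $X(m+n,l)$ is a non-zero multiple of $\mathcal I(W^n\Delta^3)$. For $0\le n\le3$, the function $W^n\Delta^3$ is a polynomial of degree at most $18$.

Let $A=w^2(w-\beta)(1-\beta w)$ and
\[
Q_\alpha=A\,\frac{W'}W-\frac\alpha{1+\beta^2}(w-\beta)^2(1-\beta w)^2 .
\]
This is a polynomial, of degree $4$ if $\alpha\ne0$. The identity $\oint(w^nA\chi)'\,dw=0$ reads
\begin{equation}\label{parts}
\mathcal I\big(w^nQ_{l/m}+m^{-1}Q^{(n)}\big)=0,\qquad n\ge0,
\end{equation}
where $Q^{(n)}$ is a polynomial of degree at most $n+3$ which does not depend on $m$ or $l$.

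The polynomial $AW'/W$ does not vanish at $\beta$ or $1/\beta$. As $\alpha\to\infty$, the roots of $Q_\alpha$ are therefore $\beta\pm c_1\alpha^{-1/2}$ and $1/\beta\pm c_2\alpha^{-1/2}$ to leading order, with $c_1c_2\ne0$. The values of $W$ at these roots are asymptotic to $\pm c_3\alpha^{1/2}$ and $\pm c_4\alpha^{5/2}$, with $c_3c_4\ne0$, so they are distinct. Evaluating at the roots, we see that for large $\alpha$ the $19$ polynomials
\[
W^n\Delta^3\quad(0\le n\le3),\qquad w^nQ_\alpha\quad(0\le n\le14)
\]
form a basis of the polynomials of degree at most $18$. Their determinant is a polynomial in $\alpha$. We exclude its zeros, and also $\alpha=0$.

For $m$ large and $l/m$ near $\alpha$, we still have a basis if the $w^nQ_\alpha$ are replaced by the polynomials in \eqref{parts}. If the four numbers vanished, $\mathcal I$ would vanish in degrees at most $18$, and then on all polynomials by \eqref{parts}. So $\chi$ would extend holomorphically to the unit disk. But $\chi$ has a pole at $\beta$.
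\end{proof}

\subsection{Proof of Theorem~\ref{spin}}
Call $k=(2m,-l)$ \emph{good} if it is exposed and $X(m,l)\ne0$. We claim that for almost every $\omega\in\D$ and every $r>0$ there are infinitely many good $k$ with $|\gamma_k|<r$.

If not, there are a small $r$, a number $N$ and a set $\mathcal F\subset\D$ of positive measure on which no good $k$ with $|k|>N$ has $|\gamma_k|<r$. We may assume that $\mathcal F$ lies in a short interval on which Lemma~\ref{hansen} applies with $\alpha=2\omega$. Note that $\nu\le|\omega|\le1/\nu$. We let $|l|\to\infty$, with $l$ of the same sign as $\omega$.

The intervals $\{|2m\omega-l|<r\}$ have length $r/m$, and consecutive ones have centers at distance about $|\omega|/m$. At least one out of any four consecutive intervals has $X(m,l)\ne0$. In the limit, these cover a proportion at least $r/C$ of any subinterval, and hence of $\mathcal F$.

At a point of $\mathcal F$ so covered, $k$ is not exposed. So $|\gamma_k-\gamma_j|<r_{1,j}$ for some $j\ne0,k$. This forces $r_{0,j}<2r$, since $|\gamma_j|\ge r_{0,j}$. It also forces
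\[
l+j_2\ne0,\qquad\dist\big((l+j_2)/\omega,\Z\big)<r_{1,j}/\nu .
\]
For each $j$, these conditions define a subset of $\mathcal F$ of measure at most $Cr_{1,j}$. By the Riemann--Lebesgue lemma in the variable $1/\omega$, the upper limit of its measure is at most $C|\mathcal F|r_{1,j}$. Dominated convergence gives
\[
\frac rC\le C\sum_{r_{0,j}<2r}r_{1,j}\le2Cc_d\,r\sum_{r_{0,j}<2r}|j|^{-3}.
\]
The last sum tends to zero with $r$, so this is false for small $r$. The claim is proved.

If the Lindstedt series converges at a frequency $\omega$ for which the claim holds, its sum is a holomorphic family of small solutions on some $\B_k$ with $k$ good. Then $\omega\in\E_k$. By Lemma~\ref{nullf}, such frequencies form a null set.\qed

\end{document}
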